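\documentclass[11pt,reqno,oneside]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\def\C{{\mathbb C}}
\def\N{{\mathbb N}}
\def\R{{\mathbb R}}
\def\cC{{\mathcal C}}
\def\cD{{\mathcal D}}
\def\cJ{{\mathcal J}}
\def\cL{{\mathcal L}}
\def\e{\varepsilon}
\def\z{\zeta}
\def\f{\varphi}
\def\vt{\vartheta}
\def\disc{\triangle}
\def\cdisc{\overline\triangle}
\def\bdisc{b\triangle}
\def\re{{\rm Re}\,}
\def\im{{\rm Im}\,}

\begin{document}
\title{Holomorphic discs characterize $(n-1)$-complete manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a complex manifold of dimension $n\ge 2$ is $(n-1)$-complete if and only if paths in it lift, in a controlled way, to families of holomorphic discs with boundaries near infinity. As a consequence, the converse of the Andreotti--Grauert vanishing theorem holds in degree $n-1$ for every $(n-1)$-convex quasi-projective manifold.
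\end{abstract}

\maketitle

\section{Introduction and the results}

Let $\disc\subset\C$ be the unit disc. A {\it disc} in a complex manifold $X$ is a continuous map $f\colon\cdisc\to X$ which is holomorphic on $\disc$. Its {\it centre} is $f(0)$ and its {\it boundary} is $f(\bdisc)$. A manifold of dimension $n$ is {\it $(n-1)$-complete} if it has a smooth exhaustion function with at least two positive Levi eigenvalues at every point, and {\it $(n-1)$-convex} if this is required only outside a compact set. A compact set is {\it full} if no component of its complement is relatively compact. Riemann domains are unramified and Hausdorff, but need not be connected.

\begin{theorem}\label{main}
For a connected noncompact complex manifold $X$ of dimension $n\ge2$ the following are equivalent.
\begin{itemize}
\item[(a)] $X$ is $(n-1)$-complete.
\item[(b)] Every compact set $K$ lies in a full compact set $K'$, empty if $K$ is empty, with the following property. If $L\supset K'$ is a full compact set and $Y$ is a locally Stein Riemann domain over $X\setminus K$, then every section of $Y$ over $X\setminus L$ extends to $X\setminus K'$.
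\item[(c)] Every compact set $K$ lies in a full compact set $K'$, empty if $K$ is empty, with the following property. If $L\supset K'$ is a full compact set and $\gamma\colon[0,1]\to X\setminus K'$ is a path with ends outside $L$, then there is a continuous family of discs $f_t$ in $X\setminus K$ such that
$$f_t(0)=\gamma(t),\qquad f_t(\bdisc)\cap L=\emptyset\qquad(0\le t\le1),$$
and $f_0$, $f_1$ are constant.
\end{itemize}
\end{theorem}

For $n=2$ this is a characterization of Stein surfaces.

Drinovec Drnov\v sek \cite{DD} proved that an $(n-1)$-complete manifold contains a proper holomorphic disc through every point in every direction; see \cite{DDF,FSS} for later developments. Her conclusion does not characterize these manifolds: it also holds for $\disc\times{\mathbb P}^{n-1}$, which contains compact hypersurfaces. Theorem \ref{main} shows that one obtains a characterization by passing from points to paths. In the cited papers the exhaustion function is given and the discs are constructed. Our main task is to construct the function from the discs.

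By Andreotti and Grauert \cite{AG}, coherent cohomology of a $q$-complete manifold vanishes in degrees $\ge q$. The converse is a classical problem, see \cite{Col2}. It holds for $q=1$ by Serre's criterion, for $q=n$ by \cite{GW}, and for smoothly bounded domains in Stein manifolds \cite{ES}. Counterexamples to the unrestricted statement have been proposed in \cite{MA}. The analogous question for line bundles has a positive answer when one positive eigenvalue is required \cite{Yan}, and a negative answer in general \cite{Ott}. Theorem \ref{main} gives the following converse for $q=n-1$.

\begin{theorem}\label{converse}
Let $A$ be a nonempty proper algebraic subset of a connected projective manifold $Z$ of dimension $n\ge2$. Assume that $X=Z\setminus A$ is $(n-1)$-convex. Then $X$ is $(n-1)$-complete if and only if $H^{n-1}(X,{\mathcal F})=0$ for every coherent analytic sheaf ${\mathcal F}$ on $X$.

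It suffices to assume this vanishing for restrictions of line bundles on $Z$. It also suffices to assume that the algebraic cohomological dimension of $X$ is at most $n-2$.
\end{theorem}

\begin{corollary}\label{ample}
Let $A\subsetneq Z$ be a connected compact submanifold of positive dimension with ample normal bundle. Then the conclusions of Theorem \ref{converse} hold for $Z\setminus A$. In particular, $Z\setminus A$ is $(n-1)$-complete if $A$ is an ample subvariety in the sense of \cite{Ott}.
\end{corollary}

\begin{corollary}\label{finite}
Let $X'\to X$ be a finite surjective holomorphic map of connected manifolds of dimension $n\ge2$. If $X'$ is $(n-1)$-complete, then so is $X$.
\end{corollary}

Section \ref{lifting} provides the implication (b)$\Rightarrow$(c). It adapts to arbitrary manifolds the ideas of J\"oricke \cite{Jor}, who described envelopes of holomorphy over Stein manifolds by discs; see also \cite{LP}. The equivalence relation, the halos and the exchange of one halo for another all come from her work.

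To prove (c)$\Rightarrow$(a) we thicken families of discs to thin tunnels. These give an exhaustion function with corners. The general smoothing theorem of Diederich and Forn\ae ss \cite{DF2} would leave us with only one positive eigenvalue. In section \ref{corners} we show that two eigenvalues can be kept unless the function has certain isolated critical points, which we call collisions. In section \ref{mainlemma} we remove a collision by running another tunnel through it. The theorems are proved in sections \ref{proof1} and \ref{proof2}.

\section{Lifting paths to discs}\label{lifting}

In this section $\Omega$ is a complex manifold of dimension $n\ge2$, $W\subset\Omega$ is open, and $I$ is a compact interval. All families are continuous. Let $\cD$ be the space of discs in $\Omega$ with boundary in $W$. A disc is {\it trivial} if its image lies in $W$. A path in $\Omega$ is {\it liftable} if it is the path of centres of a path $f_t$ in $\cD$ whose first and last discs are trivial. Replacing $f_t(\eta)$ by $f_t(\lambda(t)\eta)$ for a cut-off function $\lambda$, we can make these two discs constant.

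\begin{proposition}\label{envelope}
There is a locally Stein Riemann domain $Y$ over $\Omega$, with a section over $W$, such that every path in $Y$ with both ends in this section projects to a liftable path.
\end{proposition}

We use a theorem of Poletsky \cite[Theorem 3.1]{Pol}. Let $E\subset\C^k$ be a compact set with a basis of Stein neighborhoods, and let $f\colon E\to\Omega$ be a continuous map which near each point of $E$ is a uniform limit of holomorphic maps. Then the graph of $f$ has a Stein neighborhood $\Sigma\subset\C^k\times\Omega$. Take an embedding $e\colon\Sigma\to\C^m$ and a holomorphic retraction onto $e(\Sigma)$. We get an open set $U\subset\C^m$ and a holomorphic submersion $\Pi\colon U\to\Omega$ with $\Pi(e(u,p))=p$. We call $\tilde f(u)=e(u,f(u))$ a {\it linearization} of $f$.

We apply this to sets $T\times P$, where $T\subset\C$ is polynomially convex and $P\subset\R^l$ is compact. As in \cite{LSWZ}, we also apply it to sets
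\begin{equation}\label{hart}
(\cdisc\times\{0\}\times I)\cup\{(\z,\eta,s);\ (\z,s)\in\Gamma,\ |\eta|\le1\},
\end{equation}
where $\Gamma\subset\bdisc\times I$ is compact and contains no circle $\bdisc\times\{s\}$. These sets are polynomially convex, because their fibres over the real parameters are. Our maps will be holomorphic on the analytic discs in these sets. The local approximation then follows from the theorems of Mergelyan and Weierstrass and from Taylor expansion in $\eta$.

If $f_s$ $(s\in P)$ is a family in $\cD$ and $p(s)$ is close to $f_s(0)$, then
$$\Pi\big(\tilde f(\cdot,s)+e(0,s,p(s))-\tilde f(0,s)\big)$$
is a nearby family in $\cD$ with centres $p(s)$. We call this a {\it translation}. It shows that liftability is an open condition which does not depend on the parametrization of the path, even if pauses are allowed.

Let $T$ be either the cross $[-2,2]\cup[-i,i]$ or the disc with a tail $\cdisc\cup[1,2]$. Its {\it contour} $\kappa\colon\bdisc\to T$ goes once around $T$, passing along both sides of each segment. Let $G\colon T\times I\to\Omega$ be continuous and holomorphic in the interior of $T$, and let $x\colon I\to T$ be a path.

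\begin{lemma}\label{merg}
For each $\e>0$ there are a family of discs $g_s$ and a family of homeomorphisms $u_s$ of $\bdisc$ such that $g_s(0)=G(x(s),s)$, the set $g_s(\cdisc)$ lies within $\e$ of $G(T,s)$, and $g_s(u_s(\z))$ is within $\e$ of $G(\kappa(\z),s)$ for $\z\in\bdisc$.
\end{lemma}

\begin{proof}
Approximate a linearization $\tilde G$ by a polynomial map $P$. Take a thin Jordan domain $D\supset T$ whose boundary has a parametrization close to $\kappa$, and a family of conformal maps $\phi_s\colon\cdisc\to\overline D$ with $\phi_s(0)=x(s)$. Put
$g_s=\Pi\big(P(\phi_s(\cdot),s)-P(x(s),s)+\tilde G(x(s),s)\big)$.
\end{proof}

A {\it halo} of $G$ is a family $h\colon\bdisc\times I\to\cD$ such that $h(\z,s)$ has centre $G(\kappa(\z),s)$, and for each $s$ at least one of the discs $h(\z,s)$ is trivial.

\begin{lemma}\label{RH}
If $G$ has a halo $h$, then there is a path $F_s$ in $\cD$ with centres $G(x(s),s)$. If at an end $s$ of $I$ we have $G(T,s)\subset W$ and all discs $h(\z,s)$ are trivial, then $F_s$ is trivial.
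\end{lemma}

\begin{proof}
By Lemma \ref{merg} and a translation of $h$, we may replace $G$ by a family of discs $g_s$, with $x(s)=0$ and with $h(\z,s)$ centred at $g_s(\z)$. Choose a continuous function $\lambda\colon\bdisc\times I\to[0,1]$ which equals $1$ wherever $h$ is not trivial, and whose support $\Gamma$ contains no circle $\bdisc\times\{s\}$. Linearize $g$ and $h$ together on the set (\ref{hart}). The map
$$a(\z,\eta,s)=\tilde h(\z,\lambda(\z,s)\eta,s)-\tilde g(\z,s),$$
extended by zero, is continuous on $\bdisc\times\cdisc\times I$, holomorphic in $\eta$, and zero for $\eta=0$. Approximate it by a finite sum $\sum a_{jk}(s)\z^k\eta^j$ with $j\ge1$, $k\in{\mathbb Z}$. As in \cite{FG}, put
$$\tilde F_s(\z)=\tilde g(\z,s)+\sum a_{jk}(s)\z^{k+Nj}$$
with $N$ large. This is a disc centred at $\tilde g(0,s)$. For $|\z|=1$ and $r$ near $1$, the point $\tilde F_s(r\z)$ is close to $\tilde g(\z,s)+a(\z,(r\z)^N,s)$. Elsewhere $\tilde F_s$ is close to $\tilde g(\cdot,s)$. Hence $F_s=\Pi\circ\tilde F_s$ is defined and has the required properties.
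\end{proof}

\begin{lemma}\label{back}
If a product of paths $\gamma=\beta\alpha\alpha^{-1}\beta'$ is liftable, then so is $\beta\beta'$.
\end{lemma}

\begin{proof}
Map the left arm of the cross by $\beta$, the right arm by $\beta'$, and both vertical arms, starting from $0$, by $\alpha$. The contour traces $\gamma\gamma^{-1}$, so a lift of $\gamma$ with constant ends provides a halo.

For $0\le u\le1$ map the left arm by $\beta\,\alpha|_{[0,u]}$, the right arm by $(\alpha|_{[0,u]})^{-1}\beta'$, and the vertical arms by $\alpha|_{[u,1]}$. The contour still traces $\gamma\gamma^{-1}$, so the halo is only reparametrized. For $u=1$ the vertical arms are constant. We can now contract $\gamma$ along itself, together with its lift, to either of its ends.

We have found two deformations of the initial cross and its halo to constants. One fixes the image of $-2$ and the constant disc there, and the other does the same at $2$. Run the first one backwards with $x=-2$, then move $x$ from $-2$ to $2$, and then run the second one with $x=2$. The path $G(x(s),s)$ is $\beta\beta'$ with pauses at the ends, and Lemma \ref{RH} lifts it.
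\end{proof}

\begin{proof}[Proof of Proposition \ref{envelope}]
Let $\cD_0$ be the union of the path components of $\cD$ which contain constant discs. Call two discs in $\cD_0$ equivalent if they are joined by a path in $\cD$ whose path of centres reduces to a constant by finitely many reparametrizations and deletions of subpaths $\alpha\alpha^{-1}$. Let $Y$ be the set of classes, projected to $\Omega$ by taking centres.

The translates of a disc give a local section of $Y$. If two such sections agree at a point, then they agree at the end of every path from this point in their common domain: go back along the path, use the equivalence, and go forward again. So these sections make $Y$ a Riemann domain. The map $\cD_0\to Y$ is continuous, since linear interpolation in $\C^m$ joins a disc close to $f$ to the translate of $f$ with the same centre. Constant discs give a section over $W$.

Take a path in $Y$ with ends in this section. Cover it by finitely many local sections and join the consecutive pieces by the paths which define the equivalence. We obtain a liftable path which reduces to the projection of the given one. By Lemma \ref{back} the projection is liftable.

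It remains to show that $Y$ is locally Stein. We first prove the following claim.

{\it Let $g_s$ $(0\le s\le1)$ be a family of discs in $\Omega$, where $g_0$ is a constant in $W$. If the family of boundary curves lifts to $Y$, starting in the section over $W$, then so does the path $g_s(0)$.}

Attach to $g_s$ the tail $[1,2]\ni x\mapsto g_{s(2-x)}(1)$ and apply Lemma \ref{merg} with $x(s)=0$. We obtain a family, again denoted by $g_s$, with the same centres and with $g_0$ trivial. Its boundary curves still lift to $Y$, and after a rotation the lift of $g_s(1)$ lies in the section over $W$. So every boundary loop, based at $1$, is liftable. By translation we find $0=s_0<\dots<s_k=1$ and halos $h_j$ for $g_s$, $s\in[s_{j-1},s_j]$, whose discs at $\z=1$ are constant. We let $h_1$ consist of constant discs.

We now construct a family of maps on $\cdisc\cup[1,2]$ with a single halo. On $\cdisc$ the map is $g_s$, up to a rotation. At the start the tail and its halo are constant. While $s$ runs through $[s_{j-1},s_j]$, the circle carries $h_j$ and the tail is attached at $g_s(1)$. The tail is lengthened at its base by the path $g_s(1)\in W$, with constant discs on both sides.

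At $s=s_j$ we pause and move the point of attachment $g_s(e^{i\theta})$ from $\theta=0$ to $\theta=2\pi$. At time $\theta$ the tail consists of the boundary arc of $g_s$ from $e^{i\theta}$ back to $1$, followed by the old tail. Starting at the tip, the contour consists of four pieces:
\begin{itemize}
\item[(1)] one side of the old tail;
\item[(2)] a full turn along the boundary of $g_s$ from $1$ to $1$, first on the new part of the tail and then on the circle;
\item[(3)] the arc from $1$ to $e^{i\theta}$ on the circle, and back to $1$ on the tail;
\item[(4)] the other side of the old tail.
\end{itemize}
Keep the old halo on (1) and (4), use $h_j$ on (2), and use $h_{j+1}$ on (3). These pieces fit together, since the discs at the junctions are constant. For $\theta=2\pi$ the circle carries $h_{j+1}$ and we can continue. Lemma \ref{RH} with $x(s)=0$ now gives a path in $\cD_0$ whose image in $Y$ is the required lift. The claim is proved.

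Let $\Phi$ embed $\cdisc\times\cdisc^{n-1}$ holomorphically in $\Omega$, and let a section of $Y$ be given over the image of $(\cdisc\times\{0\})\cup(\bdisc\times\cdisc^{n-1})$. Fix $(z,w)\in\disc\times\disc^{n-1}$ and an automorphism $m$ of $\disc$ with $m(0)=z$. Move a constant disc along a path in $Y$ from the section over $W$ to the given point above $\Phi(z,0)$. Dilate it to $\Phi(m(\cdot),0)$ and continue with $\Phi(m(\cdot),sw)$. By the claim, the segment $s\mapsto\Phi(z,sw)$ lifts to $Y$. Lifts of paths to a Riemann domain depend continuously on parameters, so the section extends to the polydisc. By \cite{DG}, $Y$ is locally Stein.
\end{proof}

\section{Functions with corners}\label{corners}

Let $J$ be the complex structure of $X$. We write $\cL_\f(v)=dd^c\f(v,Jv)$ for the Levi form, where $d^c\f=-d\f\circ J$.

A {\it function with corners} is a continuous function $\rho$ together with a finite set $\cJ_p(\rho)$ of $2$-jets at each point $p$. We require that locally $\rho=\max(\f_1,\dots,\f_k)$ with smooth $\f_j$, and that $\cJ_p(\rho)$ consists of the jets of those $\f_j$ for which $\f_j(p)=\rho(p)$. These $\f_j$ are called {\it active} at $p$. When we say that two such functions agree on a set, we include their active jets.

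A smooth function $\f$ is {\it admissible} at $p$ if $\cL_\f$ has a positive eigenvalue on every complex hyperplane contained in $\ker d\f(p)$. A function with corners is admissible if its active functions are admissible at each point. A point is a {\it collision} of $\rho$ if there are active functions $\f,\vt$, a number $t\in[0,1]$ and a complex hyperplane $H\subset\ker d\f\cap\ker d\vt$ such that, at this point,
$$t\,d\f+(1-t)\,d\vt=0,\qquad t\cL_\f+(1-t)\cL_\vt\le0\ \text{ on }H.$$

We shall use the following elementary facts.
\begin{itemize}
\item[(F1)] Both notions are invariant under composition with a function which has positive derivative. Composing an admissible function with a sufficiently convex one gives every active function two positive Levi eigenvalues. This can be done on any compact set, and globally for an exhaustion function.
\item[(F2)] On a compact set, admissibility and absence of collisions survive perturbations which are small in $\cC^1$ and decrease the Levi forms only slightly.
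\item[(F3)] An admissible function $\rho$ has no local maximum. Hence no component of $\{\rho>c\}$ is relatively compact.
\end{itemize}

From now on in this section $n\ge3$. Subtracting from the local functions nonnegative functions which are flat on their zero sets, we can write
$$\rho(p)=\max\{\f_j(p);\ p\in C_j\},$$
with the same active jets. Here $\{C_j\}$ is a locally finite family of compact sets, $\f_j$ is smooth near $C_j$, and $\f_j<\rho$ on $bC_j$. For $i\ne j$ let $Z_{ij}$ be the compact set where $\f_i,\f_j$ are active and $\partial\f_i\wedge\partial\f_j=0$. By jet transversality, a small perturbation of the $\f_j$ makes $\rho$ {\it generic} in the following sense:
\begin{itemize}
\item[(G1)] where two functions are active, their differentials are not zero;
\item[(G2)] the sets $Z_{ij}$ belonging to different pairs are disjoint;
\item[(G3)] the points where two active differentials are linearly dependent over $\R$ form a closed discrete set.
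\end{itemize}
Indeed, the relevant codimensions are $2n+1$, $4n-2$ and $2n$. In particular, the collisions of a generic admissible function are isolated.

\begin{proposition}\label{smooth}
If $X$ has an admissible exhaustion function with corners and without collisions, then $X$ is $(n-1)$-complete.
\end{proposition}

Here and in the next section we use the convex function
$$k_\delta(u)=\delta\big(\sqrt{\delta^2+|u|^2}-\delta\big)\qquad(u\in\R^k,\ \delta>0).$$
Let $G=(G_a)$ be a smooth compactly supported map to $\R^k$. Then $k_\delta(G)\ge0$ tends to zero in $\cC^1$ as $\delta\to0$, and its Levi form is bounded below by $-O(\delta)$. At a zero of $G$ its $1$-jet vanishes and its Hessian is $\sum dG_a^2$.

\begin{proof}
We may assume that the given function $\rho$ is generic and that the active functions have two positive Levi eigenvalues. Fix a pair $\f=\f_i$, $\vt=\f_j$. Put $Z=Z_{ij}$ and $H=\ker\partial\f$, which is a vector bundle near $Z$. Call a point of $Z$ {\it tame} if $t\cL_\f+(1-t)\cL_\vt$ has a positive eigenvalue on $H$ for each $t\in[0,1]$. We first change $\vt$ near $Z$ so that all points of $Z$ become tame.

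On $Z$ we have $\partial\vt=\lambda\,\partial\f$ with $\lambda\ne0$, and $d\vt|_H=0$. Hence $B(v,w)=v(w\vt)$, for sections $v,w$ of $H$, defines a real bilinear form on $H|_Z$. Since $(d\f+id^c\f)([v,Jv])=-i\cL_\f(v)$, we get
\begin{equation}\label{B}
\begin{aligned}
B(v,v)+B(Jv,Jv)&=\cL_\vt(v)-(\re\lambda)\,\cL_\f(v),\\
B(v,Jv)-B(Jv,v)&=(\im\lambda)\,\cL_\f(v).
\end{aligned}
\end{equation}

{\it The basic modification.} Let $w_1,\dots,w_k$ be sections of $H$, supported near $Z$, such that
\begin{equation}\label{det}
\det\big({\rm Id}+\sigma(B(w_a,w_b))_{a,b}\big)\ne0\quad\text{on }Z\text{ for }0\le\sigma\le1 .
\end{equation}
Put $G_a=w_a\vt$ and $\vt'=\vt+k_\delta(G)$. Then
$$w_a\vt'=G_a+\sigma\sum_b(w_aw_b\vt)\,G_b,\qquad\sigma=\delta(\delta^2+|G|^2)^{-1/2}\in(0,1].$$
By (\ref{det}), in a fixed neighborhood of $Z$ the equation $d\vt'|_H=0$ implies $G=0$, so that $\vt'$ and $\vt$ have the same $1$-jet. For small $\delta$ no points of $Z$ appear outside this neighborhood. Thus replacing $\vt$ by $\vt'$ changes neither $Z$ nor $\lambda$. On $Z$ it adds $\sum_aB(v,w_a)B(w,w_a)$ to $B(v,w)$, and it adds $\sum_a\big(B(v,w_a)^2+B(Jv,w_a)^2\big)$ to $\cL_\vt(v)$. In particular, tame points stay tame and $B(v,v)$ does not decrease.

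{\it First step.} Let $Z'\subset Z$ be the compact set of points which are not tame, and let $Z''\subset Z'$ be the set where $B(v,v)\le0$ for all $v\in H$. We shall make $Z''$ empty. On $Z''$ the number $\lambda$ is not real. Otherwise (\ref{B}) gives $\cL_\vt\le\lambda\cL_\f$ on $H$, and the point is tame if $\lambda>0$ and a collision if $\lambda<0$.

Cover $Z''$ by finitely many compact subsets near each of which $H$ has a section $v$ with $\cL_\f(v)>0$, and treat them one at a time. Let $A$ be the matrix $(v_av_b\vt)$ for $v_1=v$, $v_2=Jv$ and the current $\vt$. Let $A_s$ be its symmetric part, and let $E$ be the part of our compact subset where $A_s\le0$. By (\ref{B}) the skew part of $A$ is not zero on $E$. The determinant of a $2\times2$ matrix is the sum of the determinants of its symmetric and skew parts. So for small $\eta>0$ we have, near $E$,
$$\eta\,{\rm Id}-A_s>0,\qquad\det\big(A+\sigma(\eta\,{\rm Id}-A_s)\big)>0\quad(0\le\sigma\le1).$$
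Put $S=A^{-1}(\eta\,{\rm Id}-A_s)(A^{T})^{-1}$ and $w_a=\beta\sum_b(S^{1/2})_{ab}v_b$, where $0\le\beta\le1$ is a cut-off function supported near $E$ and equal to $1$ on $E$. The determinant in (\ref{det}) equals $\det(A+\sigma\beta^2ASA^T)/\det A$, which is positive. After the basic modification we have $A_s=\eta\,{\rm Id}$ on $E$. When all subsets have been treated, $Z''$ is empty.

{\it Second step.} Cover $Z'$ by finitely many compact subsets near each of which $B(v,v)>0$ for a section $v$ of $H$. For each of them apply the basic modification with the single field $w_1=C\beta v$, where $\beta$ is a cut-off function and $C$ is large. Condition (\ref{det}) holds for every $C$, and $\cL_\vt(v)$ becomes as large as we like on the subset. For $t$ in a fixed neighborhood of $1$, the form $t\cL_\f+(1-t)\cL_\vt$ already had a positive eigenvalue on $H$, and it has only increased. For the other $t$ it is now positive on $v$. So all points of $Z$ are tame.

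By (G2) we can do this for all pairs, in disjoint neighborhoods. If the numbers $\delta$ are small, the sets $Z_{ij}$ do not change and the active functions keep two positive Levi eigenvalues.

{\it Smoothing.} Let $t_j\ge0$ be weights with sum $1$, carried by the functions active at a point. For large $\Lambda$ the form
\begin{equation}\label{form}
\sum t_j\big(\cL_{\f_j}+\Lambda|\partial\f_j|^2\big)
\end{equation}
has two positive eigenvalues. This is clear if only one weight is positive, or if the $\partial\f_j$ with $t_j>0$ span a space of dimension at least two. In the remaining case exactly two weights are positive by (G2), and we use tameness and (G1).

Choose smooth functions $0\le\theta_j\le1$, supported in $C_j$ and equal to $1$ near the set where $\f_j$ is active. Put $u=\sum\theta_je^{\chi(\f_j)}$, where $\chi$ is convex and $\chi'\ge1$. Let $t_j$ be the normalized weights proportional to $\theta_j\chi'(\f_j)e^{\chi(\f_j)}$. Fix a compact set, and suppose that $\chi'(\rho-1)\ge\Lambda$ on it. After the same normalization, $\cL_u$ is bounded below by (\ref{form}) plus terms which contain derivatives of the $\theta_j$. These terms tend to zero as $\Lambda\to\infty$. So do the weights $t_j$ on $\{\f_j\le\rho-c\}$, for each $c>0$. By compactness, $\cL_u$ has two positive eigenvalues on our set once $\Lambda$ is large enough. Hence $u$ is the required exhaustion function if $\chi'$ grows fast enough.
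\end{proof}

\section{The main lemma}\label{mainlemma}

In this section $n\ge3$, except in Lemma \ref{tunnel}. Put $Q=\cdisc\times[0,1]$, with coordinates $(z,t)$, and let $bQ$ be its whole boundary. A {\it block} is a map
$$\iota\colon Q\to X,\qquad\iota(z,t)=\Phi(z,c(t)),$$
with the following properties.
\begin{itemize}
\item[(B1)] $c(t)=(t,h(t))\in\C\times\C^{n-2}$ is a smooth curve, defined near $[0,1]$, and $\Phi$ is a locally biholomorphic map from a neighborhood of $\cdisc\times c([0,1])$ to $X$.
\item[(B2)] Near $c([0,1])$ there is a plurisubharmonic function $\psi_0$ which equals $-\infty$ on the curve and is smooth off it.
\item[(B3)] $\iota$ is injective, except that for $n=3$ it may have finitely many transverse double points. Their preimages are interior points of $Q$ with $z\ne0$ and with pairwise different values of $t$.
\end{itemize}
The path $\iota(0,\cdot)$ is the {\it core} of the block.

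\begin{lemma}\label{block}
Let $f\colon Q\to X$ be a family of discs whose path of centres is smooth near $t_0\in(0,1)$, and let $x=f(0,t_0)$. Then $f$ is a uniform limit of blocks $\iota$ with $\iota(0,t_0)=x$ whose cores converge in $\cC^1$ near $t_0$.

Given finitely many blocks and a closed discrete set, all missing $x$, we may also require that $\iota(Q)$ misses this set and the cores and boundaries of these blocks, and that the core of $\iota$ and $\iota(bQ)$ miss these blocks.
\end{lemma}

\begin{proof}
Approximate a linearization $\tilde f$ by a polynomial map $P$ on $\C^2$. After adding a small polynomial in $t$, we have $P(0,t_0)=\tilde f(0,t_0)$ and $\cC^1$ approximation of the core near $t_0$. Take $P$ generic among the maps of high degree with this value at $(0,t_0)$, and apply the transversality theorem to $\Pi\circ P$.

Complex rank less than $2$ is a condition of real codimension $2n-2>\dim Q$, so $\Pi\circ P$ is a holomorphic immersion near $Q$. Coincidence of two values has codimension $2n\ge6$. This gives (B3) and the last assertion. The normal bundle of the immersion is trivial over a convex neighborhood of $Q$. Hence for suitable holomorphic maps $v_j$ to $\C^m$, the map $\Phi(z,t,w)=\Pi\big(P(z,t)+\sum w_jv_j(z,t)\big)$ is locally biholomorphic near $Q\times\{0\}$.

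By Edlund \cite{Edl}, see also \cite{DF1}, there is a smooth function $h^*$ on $\bdisc$ whose graph is complete pluripolar in $\C^2$. By Col\c toiu \cite{Col1} this graph is the $-\infty$ set of a plurisubharmonic function $\psi^*$ which is smooth elsewhere. Put $a=h^*(e^{it_0})$ and
$$h(t)=\big(\e(h^*(e^{it})-a),0,\dots,0\big),\qquad
\psi_0=\log\Big(\exp\psi^*(e^{it},a+w_1/\e)+\sum_{j\ge2}|w_j|^2\Big).$$
Then (B2) holds, and for small $\e>0$ the other properties persist.
\end{proof}

Next we describe the tunnels. Fix $m<M-1$. For a smooth function $r>0$ on $[0,1]$ and $(z,\z)\in\cdisc\times\C^{n-1}$ put
$$D_t(z,\z)=\frac{e^{-|z|^2}|\z-c(t)|^2}{r(t)^2},\qquad\tau=\max_{0\le t\le1}(M-t-D_t).$$
Then $\tau\le M$, and $\tau\ge M-1$ on $\cdisc\times c([0,1])$. The {\it tunnel} $\{\tau\ge m\}$ shrinks to this set as $r\to0$.

\begin{lemma}\label{tunnel}
Let $n\ge2$ and let $r$ be small in $\cC^2$.
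\begin{itemize}
\item[(i)] At each point of the tunnel the maximum is attained at a single $t$. Where $0<t<1$, the function $\tau$ is smooth and admissible, and $d\tau\ne0$.
\item[(ii)] Let $r_k\to0$ in $\cC^2$. Let $p_k$ be points of the corresponding tunnels, with $0<t<1$, which converge to $(z,c(t_*))$. Assume that $-\mu_kd\tau_k(p_k)$ converges to a covector $\xi$, where $\mu_k\ge0$. Then the pull-back of $\xi$ to $Q$ is $\mu\,dt$ with $\mu\ge0$. If $\mu>0$, then $\tau_k(p_k)\to M-t_*$.
\end{itemize}
\end{lemma}

\begin{proof}
A maximizer satisfies $D_t\le M-m$, so $|\z-c(t)|=O(r(t))$. Since $r'$ is small, two maximizers differ by $O(r)$. On an interval of this length,
$$\partial_t^2D_t=e^{-|z|^2}r^{-2}\big(2|c'|^2+o(1)\big)>0.$$
This gives uniqueness and smoothness. At an interior maximizer $\partial_tD_t=-1$. Hence $\z\ne c(t)$ and, with $D=D_t$,
\begin{equation}\label{dtau}
\frac{\partial\tau}{\partial z}=\bar zD,\qquad d\tau(0,c'(t))=-1+\frac{2Dr'}{r},\qquad|d_\z\tau|\ge\frac{\sqrt D}{r}>0 .
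\end{equation}
On the holomorphic curve $s\mapsto\big(z+s,\ c(t)+(\z-c(t))e^{\bar zs}\big)$ we have $\tau\ge M-t-De^{-|s|^2}$, with equality at $s=0$. So its tangent lies in $\ker\partial\tau$, and $\cL_\tau$ is positive on it. This proves (i).

In (ii) the numbers $\mu_k\sqrt D/r_k$ are bounded by (\ref{dtau}). Since $D$ is bounded, $\mu_kD\to0$ and $\mu_kDr_k'/r_k\to0$. Thus the pull-back of $\xi$ is $(\lim\mu_k)\,dt$. If this limit is positive, then $D\to0$.
\end{proof}

A tunnel would create new collisions at the local maxima of $\rho$ on the block. The following lemma allows us to lower $\rho$ along the block beforehand.

\begin{lemma}\label{lower}
Let $\iota$ be a block, and let $\Omega\subset X$ and $Q'\subset Q\setminus bQ$ be open sets such that $\iota$ maps $Q'$ properly into $\Omega$. Put $N=\iota(Q')$. Let $b\le\rho$ be functions with corners on $\Omega$, where $\rho$ is admissible. Assume that
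\begin{itemize}
\item[(i)] $\cJ_p(b)\subset\cJ_p(\rho)$ whenever $b(p)=\rho(p)$,
\item[(ii)] $b$ agrees with $\rho$ on an open set $O$ which contains the collisions of $\rho$, and $N_0=N\setminus O$ is compact.
\end{itemize}
Then there is an admissible function $\rho'\ge b$ which agrees with $\rho$ outside a compact subset of $\Omega$ and near the collisions of $\rho$, and which has no other collisions. At the points of $N$, its active $1$-jets are as close as we wish to those of $b$.
\end{lemma}

\begin{proof}
Choose a compact neighborhood $C\subset\Omega$ of $N_0$ without collisions. All modifications will be supported in its interior. By (F1) we may assume that the active functions of $\rho$ have two positive Levi eigenvalues on $C$.

Let $G$ be a local defining map of a branch of $N$. On this branch, the kernel of the Levi form of $|G|^2$ is the complex tangent line of the branch. So this form has rank $n-1\ge2$. Cover $N_0$ by finitely many such maps $G_\alpha$, multiplied by cut-off functions, and put $R=\sum_\alpha k_\delta(\Lambda G_\alpha)$. Take $\Lambda$ large and then $\delta$ small. Then at each point of a neighborhood $V$ of $N_0$ there is a complex $2$-plane on which the Levi forms of all active functions of $\rho+R$ and of $b+R$ are uniformly positive. By (F2), $\rho+R$ is admissible and has no collisions in $C$.

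Let $\beta\ge0$ be a cut-off function on the domain of $\Phi$ which equals $1$ near
$$\{(z,c(t));\ (z,t)\in Q',\ \iota(z,t)\in N_0\}$$
and is supported close to this set. We may assume that $\psi_0\le0$ on its support. Let $\theta\ge0$ be a cut-off function on $\Omega$, flat on its zero set and equal to $1$ near $\Phi({\rm supp}\,\beta)$. Put
$$\psi(p)=\sum_{\Phi(z,\z)=p}\beta(z,\z)\psi_0(\z)-\theta(p),$$
omitting the terms with $\beta=0$. Then $\psi\le0$, and $\psi$ is smooth outside $N\cap\Phi({\rm supp}\,\beta)$. Near $N_0$ its Levi form is bounded below, and it tends to $-\infty$ at $N_0$. We shrink $V$ accordingly. For $\e>0$ define
$$\rho'=\max(\rho+\e\psi,\,b)+R .$$
Near a point where $\psi$ is not smooth we have $\rho+\e\psi<b$. Indeed, such a point lies either in $N_0$ or in $O\cap\{\theta>0\}$. So $\rho'$ is a function with corners. It agrees with $b+R$ near $N$, with $\rho+R$ on $O$, and with $\rho$ outside $C$.

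On $V$, for small $\e$, all active Levi forms at a point are positive on a common $2$-plane. This gives admissibility and excludes collisions. The compact set $C\setminus(V\cup O)$ misses $N$, so $\e\psi\to0$ in $\cC^2$ near it. By (i), the active jets of $\rho'$ on this set accumulate only on those of $\rho+R$ as $\e\to0$. So for small $\e$ the function $\rho'$ is admissible and has no collisions there either.
\end{proof}

We can now prove the main lemma.

\begin{lemma}\label{cancel}
Let $\rho$ be an admissible function with corners on $X$ whose collisions are isolated. Let $\iota$ be a block with core $\gamma$, and let $x=\gamma(t_0)$ be the only collision in $N=\iota(Q)$. Assume that, for some $M>\rho(x)+1$,
\begin{itemize}
\item[(i)] $\rho>M$ on $\iota(bQ)$,
\item[(ii)] $\rho(\gamma(t))>\rho(x)$ for $t\ne t_0$,
\item[(iii)] $(\f\circ\gamma)'(t_0)\ne0$ for every $\f$ active at $x$.
\end{itemize}
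Let $V$ be a relatively compact neighborhood of $N$ and let $\e>0$. Then there is an admissible function $\rho'$ which agrees with $\rho$ outside a compact subset of $V$, satisfies $\inf_V\rho'\ge\inf_V\rho-\e$, and has the same collisions as $\rho$ except for $x$.
\end{lemma}

\begin{proof}
We may assume that $x$ is the only collision in $V$. Consider the following condition on a function with corners.
\begin{itemize}
\item[$(*)$] If $\f$ is active at $\iota(q)$ and $\f(\iota(q))\le M$, then $d(\f\circ\iota)(q)\ne0$. If in addition $\f(\iota(q))\ge M-1$, then $d(\f\circ\iota)(q)$ is not a positive multiple of $dt$.
\end{itemize}
It is stable under small changes of the active $1$-jets on $N$.

{\it Step 1: a function $b\le\rho$ satisfying $(*)$.} Put $g_+=t(1-|z|^2)$ and $g_-=(1-t)(2+\re z)$. Where $g_\pm>0$, the form $-dg_\pm$ is not a nonnegative multiple of $dt$. The zero sets of $g_+$ and $g_-$ cover $bQ$. Compose both functions with a diffeomorphism of $Q$ which is the identity near $bQ$ and moves the two preimages of each double point to points $(z,t)$ and $(\bar z,t)$. Then they are the pull-backs of smooth functions on $X$, again denoted by $g_\pm$.

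Choose $\eta>0$ so small that on $\{g_\pm\le3\eta\}\subset Q$ the diffeomorphism is the identity and $\rho\circ\iota>M$. Let $\chi$ be smooth and nondecreasing, with zero set $(-\infty,\eta]$. Take $\chi(2\eta)$ small and $\chi'$ large on $[2\eta,\infty)$, and put $b_\pm=\rho-\chi(g_\pm)$. On $N$ we have $b_\pm>M$ where $g_\pm\le2\eta$, and $b_\pm<M-1$ where $g_\pm\ge3\eta$. Where $g_\pm\ge2\eta$, the active differentials pulled back to $Q$ are close in direction to $-dg_\pm$. So $b_\pm$ satisfy $(*)$, and $\max(b_+,b_-)$ agrees with $\rho$ near $\iota(bQ)$.

To restore $\rho$ near $x$ we add a ridge along the core for each function $\f$ active at $x$. Suppose that $(\f\circ\gamma)'(t_0)>0$; the other case is symmetric. Choose $t_2>t_0$ such that $(\f\circ\gamma)'>0$ on $[t_0,t_2]$. By (ii) there are $t_1\in(t_0,t_2)$ and a smooth function $a$ near $[t_0,1]$ such that $a'>0$ and
$$a=\f\circ\gamma\ \text{ for }t\le t_1,\qquad a<\f\circ\gamma\ \text{ on }(t_1,t_2],\qquad a<\min\big(M-1,\min_{[t_2,1]}\rho\circ\gamma\big).$$
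Near the core we use the coordinates $z$, $t=\re\z_1$ and $\nu=\z-c(t)$, in which $N$ is given by $\nu=0$. Let $\hat\f$ be a smooth function on $X$ equal to $\f$ near $\gamma([t_0,t_2])$, and put $\beta=\hat\f+a(t)-\hat\f(\gamma(t))$. For small $\eta'>0$, on the box
$$|z|\le2\eta',\qquad|\nu|\le2\eta',\qquad t_0-2\eta'\le t\le1$$
we have $\partial_t\beta>0$, $\beta<M-1$ and $\beta\le\rho$. Where $\beta=\rho$, the function $\f$ is active and has the same $2$-jet as $\beta$. Let $\chi_0$ be smooth and nondecreasing with zero set $(-\infty,\eta']$, and put
$$b_\f=\beta-\Lambda\big(\chi_0(|z|)+\chi_0(|\nu|)+\chi_0(t_0-t)\big)$$
on the box. Then $\partial_tb_\f>0$, and $b_\f=\f$ near $x$. For large $\Lambda$ we have $b_\f<\max(b_+,b_-)$ on the boundary of the box.

Finally, take a smooth function $\omega$ with $\omega'>0$ and $\omega>\inf_V\rho-\e$, such that $\omega(u)=u$ for $u\ge\inf_V\rho-\e/2$. Let $b$ be the composition of $\omega$ with the maximum of $b_+$, $b_-$ and all $b_\f$. On $V$ the function $b\le\rho$ satisfies $(*)$ and condition (i) of Lemma \ref{lower}, and it agrees with $\rho$ near $\{x\}\cup\iota(bQ)$.

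Apply Lemma \ref{lower} with $\Omega=V\setminus\iota(bQ)$. We get an admissible function $\rho_1$ on $X$ which satisfies $(*)$ and exceeds $\inf_V\rho-\e$ on $V$. It has the same collisions as $\rho$, and it agrees with $\rho$ near $\{x\}\cup\iota(bQ)$ and outside a compact subset of $V$.

{\it Step 2: the tunnel.} Take $m<\inf_V\rho_1$ and $r$ small in $\cC^2$. Then $\Phi$ maps the tunnel into $V$. We have $\tau<\rho_1\circ\Phi$ where $\tau=m$, where $|z|=1$, and where the maximizer is $0$ or $1$. Hence the maximum of $\rho_1$ and the local branches of $\tau\circ\Phi^{-1}$ is an admissible function with corners. At $x$ only $\tau$ is active, so $x$ is no longer a collision.

A collision between $\tau$ and an active function $\f$ of $\rho_1$ requires $\f=\tau\le M$ and $d\f=-\mu\,d\tau$ with $\mu\ge0$. By Lemma \ref{tunnel}(ii) and $(*)$, this is impossible if $r$ is small enough in $\cC^2$. If $\iota$ is injective, then $\Phi$ is injective on a thin tunnel and the proof is finished.

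{\it Step 3: double points.} Let $y_i$ be the double points, and let $s_i,s_i'$ be the values of $t$ at their preimages. Take a smooth function $\theta\colon[0,1]\to[0,1]$ which equals $1$ near each $s_i$ and $0$ near each $s_i'$. Put
$$r=r_0\theta+r_1(1-\theta),\qquad0<r_1\le r_0.$$
Choose small disjoint balls $B_i\subset V$ around the points $y_i$, away from the core and from $\iota(bQ)$. Each meets $N$ in two branches $N_i$ and $N_i'$, near whose closures $\theta=1$ and $\theta=0$, respectively.

Fix $r_0$ so small that the conclusions of Step 2 hold for all $r_1\le r_0$, and that the image of the tunnel overlaps itself only in fixed compact subsets of the $B_i$. Over $B_i$ the tunnel has two sheets. They carry the functions $\tau_i$ and $\tau_i'$ which belong to the constant radii $r_0$ and $r_1$.

The function $\max(\rho_1,\tau_i)$ on $B_i$ does not depend on $r_1$. It is admissible and has no collisions. It agrees with $\rho_1$ off the first sheet, and this sheet meets $N_i'$ in a compact set. Apply Lemma \ref{lower} to it along $N_i'$, with $\Omega=B_i$ and $b=\rho_1$. We get an admissible function $\hat\rho_i\ge\rho_1$ without collisions, which satisfies $(*)$ along $N_i'$ and agrees with $\max(\rho_1,\tau_i)$ near $bB_i$.

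Now let $r_1\to0$. By Lemma \ref{tunnel}(ii), for small $r_1$ there is no collision between $\hat\rho_i$ and $\tau_i'$. Put $\rho'=\max(\hat\rho_i,\tau_i')$ on $B_i$, and let $\rho'$ be the function from Step 2 elsewhere. It has all the required properties.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof1}

(a)$\Rightarrow$(b). Let $\rho$ be a smooth exhaustion function with two positive Levi eigenvalues on $\{\rho>c\}$, where $c\ge-\infty$. Let $Y$ be a locally Stein Riemann domain over this set. We show that a section over $\{\rho>a\}$, $a>c$, extends to $\{\rho>c\}$.

By \cite[Th\'eor\`eme 10]{AG}, each point of $\{\rho=a\}$ has arbitrarily small connected neighborhoods $U$ such that every holomorphic function on $U\cap\{\rho>a\}$ extends uniquely to $U$. In particular, this intersection is connected. If $U$ is small, the section maps it to a Stein open subset of $Y$. Embedding this subset in some $\C^m$, we see that the section extends to $U$. These germs form a section over the closed set $\{\rho\ge a\}$. It extends to a neighborhood, hence to $\{\rho>a'\}$ for some $a'<a$. By (F3) the extensions are unique, so we can continue down to $c$.

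Now take $K'=\{\rho\le c\}\supset K$, with $c=-\infty$ if $K=\emptyset$. Restrict the given section to $\{\rho>a\}$ for a large $a$ and extend it. The result agrees with the given section on $X\setminus L$, because $L$ is full.

(b)$\Rightarrow$(c). Apply Proposition \ref{envelope} with $\Omega=X\setminus K$ and $W=X\setminus L$. By (b) the section over $W$ extends to $X\setminus K'$. It lifts $\gamma$ to a path in $Y$ with ends in the section over $W$. So $\gamma$ is liftable.

(c)$\Rightarrow$(a). First let $n\ge3$, and fix a smooth exhaustion function $\sigma$. Given $p\in X$, put $M=\sigma(p)+2$ and apply (c) to a path which comes from far away to $p$ and returns. By Lemma \ref{block} we get a block through $p$ with $\sigma>M$ on $\iota(bQ)$. A thin tunnel around it, with $m<\min\sigma$, satisfies $\tau>\sigma$ at $p$. Moreover, $\tau<\sigma\circ\Phi$ on its boundary and where the maximizer is $0$ or $1$. By (c) we can arrange that the tunnels leave every compact set as $p\to\infty$.

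Cover each set $\{j\le\sigma\le j+1\}$ by finitely many of the open sets $\Phi(\{\tau>\sigma\circ\Phi\})$. Let $\rho(y)$ be the largest value of the functions $\tau$ at the preimages of $y$ in these tunnels. Then $\rho>\sigma$ is an admissible exhaustion function with corners. Make it generic, and let $x_1,x_2,\dots$ be its collisions.

At $x_k$ all active differentials are nonzero, and two of them have opposite directions. Take a short arc through $x_k$ which is transverse to all their kernels. On this arc $\rho$ has a strict minimum at $x_k$. By (F3) both ends can be continued within $\{\rho>\rho(x_k)\}$ to $\{\rho>M_k\}$, where $M_k>\rho(x_k)+1$. Apply (c) to this path, with $L=\{\rho\le M_k\}$ and with a set $K$ such that $K'\subset\{\rho<\rho(x_k)\}$. If there are infinitely many collisions, we can let these sets $K$ exhaust $X$.

Lemma \ref{block}, applied successively, gives a locally finite family of blocks $\iota_k$ which satisfy the assumptions of Lemma \ref{cancel}. Each of them misses the cores and the boundaries of all the others. Choose a locally finite family of relatively compact neighborhoods $V_k\supset\iota_k(Q)$ with the same property. Applying Lemma \ref{cancel} in one set $V_k$ then does not affect its assumptions for the other blocks.

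We apply the lemma in all $V_k$, with $\e=2^{-k}$, in the following order. Divide the indices into consecutive finite groups such that $V_k\cap V_l=\emptyset$ unless $k$ and $l$ lie in the same or in adjacent groups. Let $U_j$ be the union of the sets $V_k$ in the $j$-th group. Treat the even groups first and the odd groups afterwards. The process is locally finite. On $U_j$ the resulting function is at least
$$\inf\{\rho(p);\ p\in U_{j-2}\cup\dots\cup U_{j+2}\}-1,$$
so it is an exhaustion function. It is admissible and has no collisions. By Proposition \ref{smooth}, $X$ is $(n-1)$-complete.

For $n=2$ only the first part of this argument is needed. Take $c(t)=t$ and $\Phi=\Pi\circ P$ as in the proof of Lemma \ref{block}. For generic $P$ the map $\Phi$ has only folds and cusps near $Q$, so it is locally a finite branched covering. Define $\rho$ as above. By Lemma \ref{tunnel} and (F1) there is a convex increasing function $\chi$ such that all functions $\chi\circ\tau$ are strictly plurisubharmonic near $\{\tau\ge\sigma\circ\Phi\}$. Taking the maximum over the fibres of a finite branched covering preserves continuity and strict plurisubharmonicity. So $\chi\circ\rho$ is a continuous strictly plurisubharmonic exhaustion function, and Richberg's theorem makes it smooth. \qed

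\section{Proof of Theorem \ref{converse} and of the corollaries}\label{proof2}

\begin{proof}[Proof of Theorem \ref{converse}]
The necessity of the vanishing is the theorem of Andreotti and Grauert. For the converse, let $L\subset X$ be a full compact set and put $U=Z\setminus L$. Each of the stated assumptions implies that
\begin{equation}\label{ext}
\text{every section over $U$ of a line bundle on $Z$ extends to $Z$.}
\end{equation}
In the analytic case, recall that $H^n(X,\cdot)=0$ because $X$ is not compact. Serre duality then gives $H^1_c(X,F)=0$ for every line bundle $F$ on $Z$, and the usual cut-off argument gives (\ref{ext}). In the algebraic case, every section of $F$ on the formal completion of $Z$ along $A$ extends to $Z$ \cite[Theorem III.3.4]{Har}, and every component of $U$ meets $A$. Note that (\ref{ext}) forces $U$ to be connected.

We verify (b) of Theorem \ref{main}. For $K\ne\emptyset$ the proof of (a)$\Rightarrow$(b) applies, since $X$ is $(n-1)$-convex. So let $\pi\colon Y\to X$ be a locally Stein Riemann domain with a section over $X\setminus L$. We use $L^2$ estimates, in the spirit of \cite{NR}.

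Let $s$ be a nonzero section of a very ample line bundle whose zero set $H$ contains $A$, and put $S=Z\setminus H$. For a metric of positive curvature $\omega$, the function $\phi=-\log|s|^2$ is a potential of $\omega$ on $S$. Identify the connected set $U\cap S$ with its image under the section. Let $Y'$ be the component of $\pi^{-1}(S)$ which contains it. By \cite{DG}, $Y'$ is Stein. We claim that $\pi\colon Y'\to S$ is bijective.

Fix $p\in S$. Divide by $s$ the members of a basis of the space of sections vanishing at $p$. We get functions $u=(u_j)$ on $S$ such that $|u|$ is comparable to ${\rm dist}(\cdot,p)/|s|$. We also regard $u$ and $\phi$ as functions on $Y'$. We shall use the following consequence of (\ref{ext}). Let $f$ be a holomorphic $n$-form on $Y'$ such that $s^kf$ is locally square integrable on $U$ for some $k$. Then $s^kf$ extends across $H\cap U$, and hence to $Z$. So $f$ is the pull-back of a holomorphic form on $S$.

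Suppose that $y_1\ne y_2$ in $Y'$ lie over $p$. Take a compactly supported $(n,0)$-form which is holomorphic and nonzero near $y_1$ and vanishes near the other points over $p$. Correct it by H\"ormander's theorem with the weight $\phi+n\log|u|^2$. We get a holomorphic form $f$ with $f(y_1)\ne0$ and $f(y_2)=0$, for which $s^{n+1}f$ is locally square integrable on $U$. Such a form cannot be a pull-back. So $\pi$ is injective, and we regard $Y'$ as an open subset of $S$.

Suppose that $p\notin Y'$. Let $\delta$ be the distance to $Z\setminus Y'$, truncated above by a small constant. Since $Y'$ is Stein, $-\log\delta+C\phi$ is plurisubharmonic on $Y'$ for some $C>0$ \cite{Ele}. Put $\Psi=N(-\log\delta+C\phi)$, and take an algebraic $n$-form $f$ on $S$ with $f(p)\ne0$. Since $\delta\le{\rm dist}(\cdot,p)$, for large $N$ we have
$$\int_{Y'}|f|^2|u|^{-2(n+2)}e^{-\Psi}<\infty .$$
Skoda's division theorem \cite[Ch.~VIII, \S9]{Dem} gives holomorphic $n$-forms $f_j$ on $Y'$ with
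$$f=\sum u_jf_j,\qquad\int_{Y'}|f_j|^2|u|^{-2(n+1)}e^{-\Psi}<\infty .$$
Near a point of $H\cap U$, the function $\delta$ is the distance to $H$, so it is bounded below by a multiple of $|s|$. Hence $s^kf_j$ is locally square integrable on $U$ for large $k$, and the forms $f_j$ extend to $S$. Then $f(p)=0$, a contradiction. The claim is proved.

Thus the section extends over $S$. The sets $S$ cover $X$ as $s$ varies, and the extensions agree on their intersections, which are connected and meet $U$. This proves (b), and Theorem \ref{main} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{ample}]
We only need to recall why $Z\setminus A$ is $(n-1)$-convex. Let $r<n$ be the codimension of $A$, and let $E$ be the exceptional divisor of the blow-up along $A$. The bundle ${\mathcal O}(E)|_E$ is $(r-1)$-ample \cite{Ott}, hence $(\dim E-1)$-ample. By \cite{Yan} it has a metric whose curvature has a positive eigenvalue at each point. Extend this metric to ${\mathcal O}(E)$ and let $s_E$ be the canonical section. As we approach $E$, the complex tangent spaces of the level sets of $-\log|s_E|^2$ tend to those of $E$. So this exhaustion function is admissible near $E$, and (F1) applies. If $A$ is an ample subvariety, then the algebraic cohomological dimension of $Z\setminus A$ is $r-1\le n-2$ \cite{Ott}.
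\end{proof}

\begin{proof}[Proof of Corollary \ref{finite}]
Let $\pi$ be the given map. It is a finite branched covering, so paths lift and preimages of full compact sets are full. Given $K\subset X$, apply (c) in $X'$ to $\pi^{-1}(K)$. Let $K'$ be a full compact set which contains the image of $(\pi^{-1}(K))'$, and take it empty if $K$ is empty. Lift a path in $X\setminus K'$ to $X'$, apply (c) there with $\pi^{-1}(L)$, and compose the resulting discs with $\pi$. This proves (c) for $X$.
\end{proof}

\end{document}
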